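\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\na}{\nabla}
\newcommand{\pt}{\partial_t}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\title{{\sc Flowing maps to minimal surfaces:\\ the optimal rate and generic convergence}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the speed of the Teichm\"uller harmonic map flow, from a closed surface of genus at least two into any smooth closed manifold, is in $L^p$ in time for every $p>1$. Bubbling and degeneration of the domain are allowed. Consequently the flow travels a distance at most $t^{o(1)}$ by time $t$, and its tension field and Hopf differential are at most $t^{-1+o(1)}$ on a set of times of density one. The energy identity gives only $t^{1/2}$ and $t^{-1/2}$. Examples show that our bounds are optimal. For a generic smooth target metric we also show that the image of every global solution converges to a union of minimal surfaces as $t\to\infty$, with no choice of a sequence of times.
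\end{abstract}

\section{Introduction}

\subsection{Overview}

The Teichm\"uller harmonic map flow of Rupflin and Topping \cite{RT} lowers the energy of a map from a closed surface by moving the map and a hyperbolic metric on its domain together. Their main theorem says that if the domain does not degenerate, then along some sequence of times the flow approaches a branched minimal immersion or a constant, up to diffeomorphisms and bubbling. Degeneration was subsequently treated in \cite{RTZ,HRT,RTglobal}, where the limit becomes a collection of such maps. One would like to know how quickly the flow comes to rest, and whether the sequence of times matters.

The closest earlier work is that of Kohout, Rupflin and Topping \cite{KRT}. For analytic targets they prove that the flow has finite length and converges, provided it neither bubbles nor degenerates at infinite time. They also construct smooth targets in which a flow of tori has infinite length and many limits. For the harmonic map flow into analytic targets, Rupflin \cite{Rloj} has extended the \L ojasiewicz--Simon method to simple bubble trees. That method is unavailable for general smooth targets. To our knowledge, the only rate known for them is the one given by the energy identity, which puts the speed of the flow in $L^2$ in time.

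Here we lower this exponent to every $p>1$, with no hypothesis on the target or on the singularities, and we show that nothing better is true. We also prove that for generic smooth targets the limiting minimal surface does not depend on the sequence of times.

\subsection{The flow and the main results}

Let $M$ be a closed oriented surface of genus $\gamma\geq2$, let $(N,G)$ be a smooth closed Riemannian manifold, and fix $\eta>0$. For a map $u:M\to N$ and a hyperbolic metric $g$, we write $E(u,g)=\frac12\int|du|^2d\mu_g$ for the energy, $\tau_g(u)$ for the tension field and $\Phi(u,g)=4(u^*G)^{(2,0)}$ for the Hopf differential. With $P_g$ the $L^2$ projection onto holomorphic quadratic differentials, the flow is
\begin{equation}\label{flow}
\pt u=\tau_g(u),\qquad \pt g=\frac{\eta^2}{4}\Rea P_g\Phi(u,g).
\end{equation}
It preserves the area form of $g$. A \emph{solution} will mean the weak solution with smooth initial data from \cite[Theorem 1.1]{RT} and \cite{Rex}, on its maximal interval $[0,T)$. It has nonincreasing energy and is smooth except at finitely many times. Set
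\[
\norm{\na E(u,g)}^2:=\norm{\tau_g(u)}_{L^2}^2+\tfrac{\eta^2}{32}\norm{P_g\Phi(u,g)}_{L^2}^2,
\]
and let $V(t):=\norm{\na E(u(t),g(t))}$ be the \emph{speed}. At regular times,
\begin{equation}\label{energy}
-\frac{dE}{dt}=V^2=\norm{\pt u}_{L^2}^2+\eta^{-2}\norm{\pt g}_{L^2}^2.
\end{equation}
Throughout, $\Lambda$ is an upper bound for the energy. By \cite{RTpoincare}, the estimate $\norm{\Psi-P_g\Psi}_{L^1}\leq C(\gamma)\norm{\bar\partial\Psi}_{L^1}$ holds for quadratic differentials on every hyperbolic $(M,g)$. Since $\norm{\bar\partial\Phi}_{L^1}\leq CE^{1/2}\norm{\tau}_{L^2}$, this gives
\begin{equation}\label{hopf}
\norm{\Phi(u,g)}_{L^1}\leq C(\gamma,\eta,\Lambda)\norm{\na E(u,g)}.
\end{equation}

\begin{thm}\label{main}
For every $p\in(1,2]$ and $\delta>0$, every solution of \eqref{flow} with initial energy at most $\Lambda$ satisfies
\[
\int_0^TV^p\,dt\leq C_p\qquad\text{and}\qquad\int_0^tV\leq C_\delta(1+t)^\delta\quad\text{for all }t<T.
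\]
If $(N,G)$ is real analytic, then $\int_0^tV\leq C\log^A(2+t)$. Apart from $p$ and $\delta$, the constants depend only on $(N,G)$, $\gamma$, $\eta$ and $\Lambda$.
\end{thm}

Let $\ell(g)$ be the length of the shortest closed geodesic. When $\inf_t\ell(g(t))>0$, Theorem 1.4 of \cite{RT} provides times $t_i\to\infty$, orientation-preserving diffeomorphisms $f_i$ and a weakly conformal harmonic map $\bar u:(M,\bar g)\to N$ with
\begin{equation}\label{RTconv}
f_i^*g(t_i)\to\bar g\ \text{ smoothly},\qquad u(t_i)\circ f_i\rightharpoonup\bar u\ \text{ in }H^1.
\end{equation}
The maps also converge locally in every $W^{1,q}$, $q<\infty$, off a finite set, and $\bar u$ acts on $\pi_1$ as $u(0)$ does. Theorem \ref{main} yields the following quantitative form of this result.

\begin{thm}\label{asymptotics}
Let $(u,g)$ be a solution with $T=\infty$. There are a set $\mathcal T$ of regular times with $|\mathcal T\cap[0,t]|/t\to1$ and a function $\varrho(t)=t^{-1+o(1)}$ such that, for $t\in\mathcal T$ and $0<r\leq t$,
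\[
\norm{\tau_g(u)(t)}_{L^2}+\norm{\Phi(u,g)(t)}_{L^1}\leq\varrho(t),\qquad\int_{t-r}^{t+r}V\leq r\varrho(t).
\]
If $\inf_t\ell(g(t))>0$, then every sequence in $\mathcal T$ tending to infinity has a subsequence $t_i$ for which all the conclusions just recalled hold. Moreover, for each $\delta>0$, \eqref{RTconv} persists with the same $f_i$, $\bar u$ and $\bar g$ along any times $t_i'$ with $|t_i'-t_i|\leq t_i^{1-\delta}$.
\end{thm}

The factors $t^{o(1)}$ cannot be replaced by any particular function of subpolynomial growth, even in the absence of singularities. In particular, Theorem \ref{main} fails for $p=1$.

\begin{thm}\label{sharp}
Let $\psi:[1,\infty)\to[1,\infty)$ be continuous with $\psi(t)=t^{o(1)}$. There are a smooth metric on $N=S^1\times S^1\times M$ and a smooth global solution of \eqref{flow}, with $u(t)$ injective on $\pi_1$, $|du|$ bounded and $\inf_t\ell(g(t))>0$, such that for all large $t$
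\[
\norm{\tau_g(u)(t)}_{L^2}\geq\frac{\psi(t)}t,\qquad\int_0^t\norm{\pt u}_{L^2}\geq\psi(t),\qquad\int_0^t\norm{\pt g}_{L^2}\geq\psi(t).
\]
\end{thm}

The targets in these examples are exceptional. Let $\alpha(u)$ be the \emph{area measure} of $u$, that is, the push-forward to $N$ of the area element of $u^*G$.

\begin{thm}\label{generic}
On every closed manifold $N$ there is a residual set of smooth metrics $G$ for which the following holds, for all $\gamma\geq2$, all $\eta>0$ and every solution with $T=\infty$.
\begin{enumerate}
\item[(i)] There is a weakly conformal harmonic map $v$ from a closed, possibly disconnected, Riemann surface such that $\alpha(u(t))\rightharpoonup\alpha(v)$ as $t\to\infty$. The area of $v$ is $\lim_{t\to\infty}E(u(t),g(t))$.
\item[(ii)] If $u(0)$ is injective on $\pi_1$, there are a branched minimal immersion $\bar u:(M,\bar g)\to N$ with the same action on $\pi_1$ and diffeomorphisms $f_t$ such that $f_t^*g(t)\to\bar g$ smoothly and $u(t)\circ f_t\rightharpoonup\bar u$ in $H^1$ as $t\to\infty$.
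\end{enumerate}
\end{thm}

In case (ii), the conditions $T=\infty$ and $\inf_t\ell(g(t))>0$ are automatic by \cite[Section 3.1]{RT}.

Theorem \ref{main} comes from a quantitative Sard theorem for $E$ on the whole noncompact space of maps and metrics.

\begin{thm}\label{sard}
For $0<\ep\leq\frac12$, let $\mathcal N(\ep)$ be the least number of intervals of length $\ep$ that cover
\[
\{E(u,g):\ u\text{ smooth},\ g\text{ hyperbolic},\ E(u,g)\leq\Lambda,\ \norm{\na E(u,g)}\leq\ep\}.
\]
Then $\mathcal N(\ep)\leq C_\delta\ep^{-\delta}$ for every $\delta>0$. If $(N,G)$ is real analytic, then $\mathcal N(\ep)\leq C|\log\ep|^A$ for some $C$ and $A$.
\end{thm}

\begin{rmk}
In particular, for any smooth target, the areas at most $\Lambda$ of branched minimal immersions of $M$ form a set of box dimension zero.
\end{rmk}

\begin{rmk}
We do not prove that the flow has finite length for generic $G$, which would remove the diffeomorphisms from Theorem \ref{generic}(ii). Nor do we determine the best exponent $A$ for analytic targets.
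\end{rmk}

We outline the proof of Theorem \ref{sard}. In finite dimensions it is a theorem of Yomdin \cite{Yom}, and the use of near-critical values to bound the length of gradient lines goes back to \L ojasiewicz and Kurdyka; see \cite{DK}. The problem is to cover the almost critical pairs by few finite-dimensional charts with uniform bounds. Conformally, bubbles and collars both appear as long cylindrical necks. We show that a neck of length at least $c/\ep$ can be cut with an error $O(\ep)$. On shorter necks the tension is $O(\ep^{1/2})$ in a weighted norm for which the inverse function theorem is uniform. This loss is harmless, because the errors of the reduction are quadratic. Each chart covers a fixed \emph{ratio} of neck lengths, so a power of $|\log\ep|$ charts suffices. A different reduction across one neck, for exactly harmonic spheres in analytic targets, is recorded in Yin's notes \cite{Yin}.

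Section \ref{models} sets up the description of necks, and Section \ref{sardsect} proves Theorem \ref{sard}. The applications to the flow are in Section \ref{asymp}, and the examples are in Appendix \ref{example}.

\section{A conformal description of bubbles and collars}\label{models}

Embed $N$ in $\R^K$, analytically if $N$ is analytic, and let $\pi$ be the nearest point projection on a tubular neighbourhood $U$. Extend $G$ to $U$ as $\pi^*G+|d(\mathrm{id}-\pi)|^2$. Then $N$ is the fixed set of the isometry $2\pi-\mathrm{id}$, so it is totally geodesic. We may therefore regard our maps as maps into $U$, with $\tau_h(u)=\Delta_hu+\Gamma(u)(du,du)$.

Fix $\kappa_0>0$, smaller than the energy of any nonconstant harmonic sphere, such that maps from the unit disc to $N$ satisfy
\begin{equation}\label{small}
\norm{\na^2u}_{L^2(D_{1/2})}\leq C\big(\norm{\na u}_{L^2(D_1)}+\norm{\tau(u)}_{L^2(D_1)}\big)\quad\text{if }E(u;D_1)\leq2\kappa_0;
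\end{equation}
see \cite{SU} and \cite[Lemma 3.3]{RT}.

Our families will be indexed by a set with an ultrafilter. Limits in $n$ are taken along the ultrafilter, and \emph{almost all $n$} means all $n$ in some member of it. Every family in a compact Hausdorff space then converges, which takes the place of passing to subsequences.

\begin{defn}
A \emph{model} consists of a compact oriented surface $Z_0$, called the \emph{core}, and metrics $h_\si$ on it for $\si$ near $0$ in a Euclidean space. The core may be disconnected, and its boundary circles are parametrised by $S^1$ and grouped into $k\geq0$ pairs. The metrics have a common area form, equal $ds^2+d\theta^2$ near the boundary, and depend real analytically on $\si$ in each $C^j$ norm.
\end{defn}

For $L\in\N^k$, let $\Sigma_L$ be the closed oriented surface obtained by joining the $i$th pair by a flat \emph{neck} $[0,L_i]\times S^1$. Attaching $[0,\infty)\times S^1$ to each boundary circle instead gives a surface $Z$, and $(Z,h_0)$ is conformally a closed surface $\bar Z$ with punctures. The core together with the parts $s\leq R$ of the ends is denoted by $Z_R$. It is also a subset of $\Sigma_L$ when all $L_i>2R$.

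The \emph{cells} of $\Sigma_L$ are the core and the pieces $C_j=[j-1,j]\times S^1$ of the necks. Each cell $Q$ has a \emph{weight} $\om_Q$. It is $1$ for the core, and $\om_j=\min(j,L_i+1-j)$ for $C_j$ in the $i$th neck.

A model \emph{carries} hyperbolic metrics $g_n$ if, for almost all $n$, $(M,g_n)$ is identified conformally with $(\Sigma_{L_n},h_n)$, where $h_n=h_{\si_n}$, $\si_n\to0$ and all $L_{n,i}\to\infty$. Such a model always exists, because the Deligne--Mumford space is compact and is covered by plumbing coordinates \cite{HK,Wol}. To match our conventions, represent each conformal structure by its metric with the given area form, and absorb the twist and fractional length of each neck into $\si$. For the latter, move a unit cylinder into the core and give it the conformal structure $|d(s+i\theta+c\chi(s))|^2$, where $\chi$ rises from $0$ to $1$ and $c\in\C$ is a new parameter, centred at its limit.

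The next lemma is a form of bubble tree compactness; compare \cite{CT}.

\begin{lemma}\label{bubbles}
Let $(u_n,g_n)$ be smooth pairs with energy at most $\Lambda$. Suppose there are measures $\mathfrak m_n$ with $\mathfrak m_n(M)\to0$ such that
\begin{equation}\label{T}
\norm{\tau(u_n\circ\varphi)}_{L^2(D_{1/2})}^2\leq\mathfrak m_n(\varphi(D_1))
\end{equation}
for every conformal embedding $\varphi:D_1\to(M,g_n)$ with $E(u_n\circ\varphi)\leq\kappa_0$. Then some model carries $g_n$ and has the following properties.
\begin{enumerate}
\item[(i)] For some $r>0$ and almost all $n$, the energy on every $h_n$-ball of radius $r$ is at most $\kappa_0$. Moreover $\norm{\tau_{h_n}(u_n)}_{L^2(h_n)}\to0$.
\item[(ii)] $u_n\to u_\infty$ in $H^2_{loc}(Z)$, where $u_\infty$ is smooth and harmonic on $\bar Z$.
\item[(iii)] For each $\kappa>0$ there is $R$ such that, for almost all $n$, $\norm{\na u_n}_{H^1(Q)}\leq\kappa$ whenever $\om_Q\geq R$.
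\item[(iv)] Each component of $\bar Z$ is a sphere or comes from the Deligne--Mumford limit of $g_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In any model carrying $g_n$, the maps have a weak limit in $H^1_{loc}(Z)$ of energy at most $\Lambda$. We use two operations. Each adds a sphere to $\bar Z$ and preserves the old components and the weak limit on them.

(A) Given cells $Q_n$ with $\om_{Q_n}\to\infty$, move $Q_n$ and its two neighbours into the core. This adds a cylinder to $Z$.

(B) Given $x_n\to x\in Z$ and $r_n\to0$, we add the plane seen at scale $r_n$ around $x_n$. Enlarge the core so that it contains a disc $D$ around $x$. Choose $h_\si$-holomorphic coordinates $z_\si$ on $D$, analytic in $\si$, with $z_0(x)=0$. For instance, let $\Rea z_\si$ be $h_\si$-harmonic with the boundary values of $\Rea z_0$. With $\chi\in C_c^\infty(D)$ equal to $1$ near $x$, give $D$ the new holomorphic coordinate
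\[
\chi\,(z_0+a)+(1-\chi)z_\si,
\]
where $a\in\C$ is a new parameter. For small $(\si,a)$ this coordinate has the same image as $z_\si$ and agrees with it near $\partial D$, so the conformal type is unchanged. The choice $a_n=z_{\si_n}(x_n)$ alters the identifications by diffeomorphisms tending smoothly to the identity, and makes $x_n=x$. Now $z_0$ is holomorphic on a fixed disc $\{|z_0|\leq2r_*\}$ for all parameters. Declare $\{r_n'\leq|z_0|\leq r_*\}$ to be a neck, with $r_n'\in[r_n,er_n]$ chosen to make its length an integer, and add the rescaled disc $\{|z_0|\leq r_n'\}$ to the core.

Among the models reached from the Deligne--Mumford model by finitely many operations, choose one whose weak limit has energy within $\kappa_0/2$ of the supremum. Then (iv) holds.

If the first claim of (i) fails, the smallest radius $r_n$ of a ball with energy $\kappa_0$ tends to $0$. Apply (B) at the centres of these balls, after (A) if they leave every $Z_R$. On the new plane, \eqref{small} and \eqref{T} give $H^2_{loc}$ bounds. The limit there thus has energy at least $\kappa_0$, contrary to our choice. The second claim of (i) follows by summing \eqref{T} over a cover of bounded overlap.

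Hence $u_n$ is bounded in $H^2_{loc}(Z)$ and converges in $W^{1,4}_{loc}$. By the equation it converges in $H^2_{loc}$. Removal of singularities \cite{SU} gives (ii).

If (iii) fails, then by (i) and \eqref{small} there is $c>0$ such that the largest weight of a cell with energy at least $c$ tends to infinity. Operation (A) at these cells produces a nonconstant harmonic sphere, again contrary to our choice.
\end{proof}

Consider one neck of this model and omit the index $n$. Let $u^\circ(s)$ be the mean of $u$ over $\{s\}\times S^1$ and let $u^\perp=u-u^\circ$. With respect to the flat metric, set
\begin{gather*}
a_j=\norm{\na u}_{H^1(C_j)},\qquad b_j=\norm{u^\perp}_{H^2(C_j)},\qquad\tau_j=\norm{\tau(u)}_{L^2(C_j)},\\
\hat\tau_j=\sum_ie^{-|i-j|/2}\tau_i,\qquad\beta_j=e^{-\om_j/2}+\hat\tau_j,\\
q(s)=\int_{\{s\}\times S^1}\big(|u_s|_G^2-|u_\theta|_G^2\big)d\theta,\qquad q_j=\int_{j-2}^{j+1}|q|\,ds,
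\end{gather*}
where $q=0$ off the neck. Thus $\sum q_j\leq C\norm{\Phi}_{L^1}$. The first estimate below is a version of the angular energy decay of \cite{QT,LW}.

\begin{lemma}\label{neck}
For almost all $n$, and with $C$ independent of $n$ and $j$,
\[
b_j\leq C\beta_j,\qquad a_j^2\leq C(\beta_j^2+q_j),\qquad\norm{\na^2u}_{L^2(C_j)}\leq C(\beta_j+a_j^2).
\]
\end{lemma}

\begin{proof}
Let $w\in H^2(\R\times S^1)$ have compact support and $w^\circ=0$. Its $m$th Fourier mode is the convolution of that of $\Delta w$ with $-e^{-|ms|}/(2|m|)$. Together with interior estimates this gives
\begin{equation}\label{decay}
\norm{w}_{H^2(C_j)}\leq C\sum_ie^{-|i-j|}\norm{\Delta w}_{L^2(C_i)}.
\end{equation}
All $a_i$ are bounded, by Lemma \ref{bubbles}(i) and \eqref{small}. Take $\kappa$ small and $R$ as in Lemma \ref{bubbles}(iii). Since $\Gamma(u^\circ)(du^\circ,du^\circ)$ does not depend on $\theta$, for $\om_i\geq R$ we have
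\[
\norm{\Delta u^\perp}_{L^2(C_i)}\leq C\tau_i+\norm{\Gamma(u)(du,du)-\Gamma(u^\circ)(du^\circ,du^\circ)}_{L^2(C_i)}\leq C\tau_i+C_0\kappa b_i,
\]
where $C_0$ denotes constants depending only on the target. Cut off $u^\perp$ in the first and last cell and apply \eqref{decay}:
\[
b_j\leq\sum_ie^{-|i-j|}\big(C\tau_i+C\mathbf 1_{\{\om_i\leq R\}}+C_0\kappa b_i\big).
\]
It follows that $\hat b_j=\sum_ie^{-|i-j|/2}b_i$ satisfies $\hat b_j\leq C\beta_j+C_0\kappa\hat b_j$. For small $\kappa$ this proves the first estimate.

The definition of $q$ gives
\begin{equation}\label{qest}
\norm{\na u}_{L^2(C_j)}^2\leq C\int_{j-1}^j|q|\,ds+Cb_j^2.
\end{equation}
The second estimate follows from this and \eqref{small}, because $\tau_j\leq\beta_j$ and $\beta_{j\pm1}\leq C\beta_j$. It is trivial when $\om_j=1$. The third follows from $\norm{\partial_s^2u^\circ}_{L^2(C_j)}\leq\norm{\Delta u}_{L^2(C_j)}\leq C(\tau_j+a_j^2)$.
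\end{proof}

\section{A quantitative Sard theorem for the energy}\label{sardsect}

\subsection{A reduction that is uniform in the neck lengths}

Fix a model. For functions on $(\Sigma_L,h_0)$ with values in $\R^K$, define
\[
\norm f_Y=\sum_Q\om_Q\norm f_{L^2(Q)},\qquad
\norm w_X=\norm w_{L^\infty}+\Big(\sum_Q\om_Q\norm{\na w}_{L^4(Q)}^2\Big)^{1/2}+\norm{\na^2w}_Y.
\]
For each $L$ these are equivalent to the $L^2$ and $H^2$ norms. By Cauchy--Schwarz,
\begin{equation}\label{products}
\big\||\na w||\na w'|\big\|_Y\leq\norm w_X\norm{w'}_X,\qquad
\norm{L_i^{-1}\mathbf 1_{i\text{th neck}}\na w}_Y\leq C\norm w_X.
\end{equation}
Here and throughout this subsection, constants do not depend on $L$.

\begin{lemma}\label{linear}
If all $L_i\geq5$, then $\norm w_X\leq C(\norm{\Delta w}_Y+\norm w_{L^2(Z_2)})$.
\end{lemma}

\begin{proof}
Interior estimates bound $\norm w_{H^2(Z_1)}$ by the right-hand side. After a cut-off we may therefore assume that $w$ is supported inside one neck, of length $l$ say, and must show $\norm w_X\leq C\norm{\Delta w}_Y$. For $w^\perp$ this follows from \eqref{decay} and $\om_j\leq(1+|i-j|)\om_i$.

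For the mean, write $w^\circ(s)=-\int\mathcal G(s,s')\,\partial_s^2w^\circ(s')\,ds'$, where
\[
\mathcal G(s,s')=\min(s,s')\big(l-\max(s,s')\big)/l.
\]
If $s'\leq l/2$, then $\mathcal G\leq s'$, while $|\partial_s\mathcal G|$ is at most $1$ for $s<s'$ and equals $s'/l$ for $s>s'$. Hence
\[
\sum_j\om_j\sup_{C_j}|\partial_s\mathcal G(\cdot,s')|^2\leq C(1+s')^2.
\]
The case $s'\geq l/2$ is symmetric, and Minkowski's inequality finishes the proof.
\end{proof}

We vary the neck lengths on a fixed surface as follows. Fix $\chi\in C_c^\infty((\frac13,\frac23))$ with $\int\chi=1$. For small $\nu=(\si,\mu)$, with $\mu\in\R^k$, let $h_\nu$ equal $h_\si$ on the core and
\[
\lambda\,ds^2+\lambda^{-1}d\theta^2,\qquad\lambda=1+\mu_i\chi(s/L_i),
\]
on the $i$th neck. These metrics have a common area form. If the numbers $L_i'=(1+\mu_i)L_i$ are integers, then $s\mapsto\int_0^s\lambda$ defines a conformal diffeomorphism
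\begin{equation}\label{stretch}
S:(\Sigma_L,h_\nu)\to(\Sigma_{L'},h_\si).
\end{equation}
Pull-back by $S$ is uniformly bounded on $Y$ and on $X$. For $X$ this uses $|\lambda'|\leq C/L_i$ and \eqref{products}.

Call a harmonic map $v_\infty:\bar Z\to N$ \emph{matched} if it has the same value at the two punctures of each pair. On each end, with limit $y$ say, cut off $v_\infty-y$ over $R\leq s\leq R+1$. For large $R$ this gives a map $v^R$ into $U$, which makes sense on $\Sigma_L$ whenever all $L_i>3(R+1)$. Its derivatives are $O(e^{-\om_Q})$ on each cell $Q$, uniformly in $R$, and $v^R\circ S=v^R$.

\begin{prop}\label{reduction}
Let $v_\infty$ be matched. There are $m$, $R_0$, $C$ and $r,r'\in(0,1)$ such that for all $R\geq R_0$ and all $L$ with $L_i>3(R+1)$ there is a function $F=F_{R,L}$ on $B_r\subset\R^m$ with the following properties.
\begin{enumerate}
\item[(i)] Each derivative of $F$ is bounded independently of $R$ and $L$. If $N$ is analytic, $F$ has a uniformly bounded holomorphic extension to the complex ball of radius $r$.
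\item[(ii)] If $\norm{v-v^R}_X+|\nu|\leq r'$, and $\tau$ and $\Phi$ are those of $(v,h_\nu)$, then some $\xi\in\bar B_{r/2}$ satisfies
\[
|E(v,h_\nu)-F(\xi)|\leq C\norm\tau_Y^2,\qquad|\na F(\xi)|\leq C\big(\norm\tau_{L^1}+\norm\Phi_{L^1}+\norm\tau_Y^2\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The gradient of $w\mapsto E(v^R+w,h_\nu)$ for the Euclidean $L^2$ product is
\[
\mathcal D(w,\nu)=-G(v^R+w)\,\tau_{h_\nu}(v^R+w).
\]
With $v=v^R+w$, it is a sum of terms $\na^2v$, $\na v\otimes\na v$ and $\na h_\nu\otimes\na v$, multiplied by smooth functions of $v$ and $h_\nu$. By \eqref{products}, the map $\mathcal D$ into $Y$ and the energy are smooth on a ball of fixed radius in $(w,\nu)$, with all derivatives uniformly bounded. If $N$ is analytic, both extend to uniformly bounded holomorphic maps on a complex ball of fixed radius.

The second variation $\mathcal H$ of the energy at $v_\infty$ is a symmetric form on $H^1(\bar Z,\R^K)$ with finite-dimensional kernel $\mathcal K$. Choose a subspace $W\subset C_c^\infty(Z,\R^K)$ of the same dimension such that the $L^2(h_0)$ pairing of $W$ with $\mathcal K$ is nondegenerate. Let $\Pi$ be the $L^2(h_0)$ projection onto $W$. For large $R$, $w\in X$ and $\zeta\in W$, define
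\[
\Theta(w,\zeta,\nu)=\big(\mathcal D(w,\nu)-\zeta,\ \Pi w,\ \nu\big)\in Y\times\R^m.
\]

We claim that $d\Theta(0)$ has a uniformly bounded inverse when $R$ is large. Write $\mathcal J=\partial_w\mathcal D(0,0)$. As $d\Theta(0)$ is block triangular and Fredholm of index zero, it suffices to prove
\begin{equation}\label{apriori}
\norm w_X+|\zeta|\leq C\big(\norm{\mathcal Jw-\zeta}_Y+|\Pi w|\big).
\end{equation}
Suppose this fails along a sequence with $R_j\to\infty$ and $\norm{w_j}_X+|\zeta_j|=1$. For a subsequence, $\zeta_j\to\zeta$ and $w_j\rightharpoonup w$ in $H^2_{loc}(Z)$. The limit is bounded and has finite Dirichlet integral, so $w\in H^1(\bar Z)$. It satisfies $\Pi w=0$ and $\mathcal H(w,w')=\int\zeta\cdot w'$ for $w'\in C_c^\infty(Z)$, hence by density for all $w'\in H^1(\bar Z)$. Taking $w'\in\mathcal K$ gives $\zeta=0$. Then $w\in\mathcal K\cap\ker\Pi=\{0\}$. Thus $w_j\to0$ in $W^{1,4}_{loc}(Z)$. On each cell,
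\[
|\mathcal Jw_j+G(v^{R_j})\Delta w_j|\leq Ce^{-\om_Q}(|w_j|+|\na w_j|),
\]
so $\norm{\Delta w_j}_Y\to0$. Lemma \ref{linear} now gives $\norm{w_j}_X\to0$, a contradiction. This proves \eqref{apriori}.

By the inverse function theorem, $\Theta$ has a local inverse on a ball of uniform radius $3r$ about $\Theta(0)$. The inverse has uniformly bounded derivatives and is holomorphic in the analytic case. For a uniform $r'$, its image contains the ball of radius $r'$ about $0$, and $\Theta$ maps that ball to within $r/4$ of $\Theta(0)$. Also $\norm{\Theta(0)}\leq CRe^{-R}\leq r/4$ for large $R$. For $f\in Y$ and $\xi\in\R^m$ of norm less than $r$, write $\Theta^{-1}(f,\xi)=(w,\zeta,\nu)$ and set
\[
\mathcal E(f,\xi)=E(v^R+w,h_\nu),\qquad F(\xi)=\mathcal E(0,\xi).
\]
Then (i) holds.

At $f=0$ the gradient $\mathcal D(w,\nu)=\zeta$ lies in $W$. Varying $f$ with $\xi$ fixed keeps $\nu$ fixed and moves $w$ in $\ker\Pi=W^\perp$. Hence $\partial_f\mathcal E(0,\xi)=0$ for \emph{every} $\xi$, and Taylor's theorem gives
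\begin{equation}\label{quadratic}
|\mathcal E(f,\xi)-F(\xi)|+|\partial_\xi\mathcal E(f,\xi)-\na F(\xi)|\leq C\norm f_Y^2.
\end{equation}
Given $(v,\nu)$ as in (ii), put $(f,\xi)=\Theta(v-v^R,0,\nu)$. Then $\norm f_Y\leq C\norm\tau_Y$ and $\mathcal E(f,\xi)=E(v,h_\nu)$. A unit variation of $\xi$ produces variations $\dot w$ and $\dot h$ that are uniformly bounded in $L^\infty$. The first variation of the energy is $-\int(\langle\tau,\dot w\rangle+\frac14\langle\Rea\Phi,\dot h\rangle)$, so $|\partial_\xi\mathcal E(f,\xi)|\leq C(\norm\tau_{L^1}+\norm\Phi_{L^1})$. With \eqref{quadratic} this proves (ii).
\end{proof}

\subsection{Cutting the long necks}

Almost critical maps need not be close to any $v^R$, since their necks may trace out long curves. We now show that such necks can be discarded.

\begin{prop}\label{cut}
Let $E(u_n,g_n)\leq\Lambda$ and $\norm{\na E(u_n,g_n)}\leq\ep_n$, where $0<\ep_n\to0$. There are a model, a matched harmonic map $v_\infty$, parameters $\si_n\to0$, lengths $L_{n,i}\to\infty$ with $\ep_nL_{n,i}\to0$, and maps $v_n:(\Sigma_{L_n},h_{\si_n})\to U$ such that for almost all $n$
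\begin{equation}\label{errors}
|E(v_n)-E(u_n,g_n)|+\norm{\tau(v_n)}_{L^1}+\norm{\Phi(v_n)}_{L^1}+\norm{\tau(v_n)}_Y^2\leq C\ep_n,
\end{equation}
and
\begin{equation}\label{close}
\lim_{R\to\infty}\lim_n\norm{v_n-v^R}_X=0.
\end{equation}
\end{prop}

\begin{proof}
By the Schwarz lemma, \eqref{T} holds with $\mathfrak m_n=C|\tau_{g_n}(u_n)|^2d\mu_{g_n}$. Take the model of Lemma \ref{bubbles}, omit the index $n$, and write $g=\rho^2h$. Every point of a cell $Q$ is the centre of a conformally immersed disc of $h$-radius comparable to $\om_Q$. The Schwarz lemma therefore gives $\rho\leq C/\om_Q$ on $Q$. Since $\int\rho^{-2}|\tau_h|^2d\mu_h=\norm{\tau_g}_{L^2(g)}^2$, we obtain
\begin{equation}\label{weighted}
\sum_Q\om_Q^2\norm{\tau_h(u)}_{L^2(Q)}^2\leq C\ep^2.
\end{equation}
By Young's inequality, Cauchy--Schwarz and \eqref{hopf}, on each neck
\begin{equation}\label{sums}
\sum\om_j^2\hat\tau_j^2\leq C\ep^2,\qquad\sum\hat\tau_j\leq C\ep,\qquad\sum q_j\leq C\ep.
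\end{equation}

Call a neck of length $l$ \emph{long} if $\lim_n\ep l\in(0,\infty]$. On such a neck, put $J=\lceil\ep^{-1/2}\rceil$, $I=[J-2,l-J+2]$ and $\bar q=\max_I|q|$. On the cells in $I\times S^1$ we have $\beta_j\leq C\ep$, so \eqref{qest} gives $\norm{\na u}_{L^2(C_j)}\leq C(\bar q^{1/2}+\ep)$. Since $|I|\geq c/\ep$ and $\int|q|\leq C\ep$, we have $\min_I|q|\leq C\ep^2$. Integration by parts in $\theta$ shows that $q'=2\int\langle\tau,u_s\rangle d\theta$. Therefore
\[
\bar q\leq C\ep^2+C(\bar q^{1/2}+\ep)\sum\tau_j\leq C\ep^2+C\ep\,\bar q^{1/2},
\]
and $\bar q\leq C\ep^2$. By Lemma \ref{neck} and \eqref{sums},
\begin{equation}\label{middle}
a_j\leq C\ep\quad\text{if }\om_j\geq J,\qquad\qquad\sum_{\om_j\geq J}a_j^2\leq C\ep.
\end{equation}

Discard the cells with $\om_j>J$ from each long neck. On each of the two cells with $\om_j=J$, use a cut-off to interpolate between $u$ and one of its values on that cell. Then attach a fixed disc on which the map is constant, and count this disc as part of the core. Each long neck has become two necks of length $J$. This defines the new model and the maps $v_n$. The number $l_*$ of retained cells satisfies $\ep l_*\to0$, and no weight has increased. The modified cells have new weight $1$, and by \eqref{middle} the map on them is within $C\ep$ of a constant in $H^2$.

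The first three terms in \eqref{errors} are now controlled by \eqref{middle}, \eqref{weighted} and \eqref{hopf}. For the last, \eqref{weighted} gives $\norm{\tau(v_n)}_Y\leq C\ep\,l_*^{1/2}\leq C\ep^{1/2}$.

To prove \eqref{close}, we sum over the retained cells, using the old weights. By \eqref{sums},
\[
\sum_{\om_j>R}\om_j\beta_j\leq Ce^{-R/4}+C\ep\,l_*^{1/2},\qquad\sum\om_jq_j\leq C\ep l_*,\qquad\sum q_j^{1/2}\leq C(\ep l_*)^{1/2}.
\]
Lemma \ref{neck} then yields
\begin{equation}\label{tail}
\lim_n\sum_{\om_j>R}\big(a_j+\om_ja_j^2+\om_j\norm{\na^2u}_{L^2(C_j)}\big)\leq Ce^{-R/4}.
\end{equation}
Let $v_\infty$ equal $u_\infty$ on the old components, and the limits of the constant values on the new spheres. The oscillation of $u$ on $C_j$ is at most $Ca_j$, so \eqref{tail} shows that $v_\infty$ is matched. Finally, \eqref{close} follows from Lemma \ref{bubbles}(ii) on the old $Z_{R+1}$ and from \eqref{tail} elsewhere.
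\end{proof}

\subsection{A proof of Theorem \ref{sard}}

We use Yomdin's theorem on polynomials \cite{Yom}: \emph{if $P$ is a real polynomial of degree at most $d$ on $\R^m$, $d\geq1$, then $\{P(x):|x|\leq1,\ |\na P(x)|\leq\ep\}$ is covered by $Cd^C$ intervals of length $\ep$, where $C=C(m)$.} The polynomial dependence on $d$ follows from the bounds on the number and path diameter of the pieces of a polynomial sublevel set in \cite[Proposition 29]{Don}; see also \cite{DK}.

For a function $F$ as in Proposition \ref{reduction} and a constant $C_1$, consider
\[
\mathcal C_\ep(F)=\{F(\xi):\ |\xi|\leq r/2,\ |\na F(\xi)|\leq C_1\ep\}.
\]
For any fixed $d$, cover $\bar B_{r/2}$ by $C\ep^{-m/d}$ balls of radius $r\ep^{1/d}/4$. On each of them, $F$ is within $C_d\ep$ in $C^1$ of its Taylor polynomial of degree $d$. So $\mathcal C_\ep(F)$ is covered by $C_d\ep^{-m/d}$ intervals of length $\ep$. In the analytic case a single Taylor polynomial of degree $C|\log\ep|$ is within $\ep$ of $F$ in $C^1(\bar B_{r/2})$, so $C|\log\ep|^C$ intervals suffice. These bounds do not depend on $R$ or $L$.

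\begin{proof}[Proof of Theorem \ref{sard}]
Let $\mathcal I$ be the set of all triples $n=(u_n,g_n,\ep_n)$ with $0<\ep_n\leq\frac12$, $E(u_n,g_n)\leq\Lambda$ and $\norm{\na E(u_n,g_n)}\leq\ep_n$. Call $\mathcal I'\subset\mathcal I$ \emph{small} if the sets $\{E(u_n,g_n):n\in\mathcal I',\ \ep_n=\ep\}$ satisfy the asserted covering bound, with some constants. Subsets and finite unions of small sets are small. Suppose that $\mathcal I$ is not small. Then the complements of small sets form a filter, which we extend to an ultrafilter. This ultrafilter contains no small set. Each set $\{\ep_n\geq c\}$ with $c>0$ is small, so $\ep_n\to0$.

Apply Proposition \ref{cut}, and then Proposition \ref{reduction} to $v_\infty$. For small $\kappa>0$ let $\mathbb L=\{\lceil(1+\kappa)^j\rceil:j\in\N\}$. For almost all $n$ we can write
\[
L_{n,i}=(1+\mu_{n,i})L^0_{n,i},\qquad L^0_{n,i}\in\mathbb L,\quad0\leq\mu_{n,i}\leq\kappa.
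\]
Pull $v_n$ back to $\Sigma_{L_n^0}$ by \eqref{stretch}. By \eqref{close} we can fix $\kappa$ and $R$ so that Proposition \ref{reduction}(ii) applies for almost all $n$. By \eqref{errors}, $E(u_n,g_n)$ then lies within $C\ep_n$ of $\mathcal C_{\ep_n}(F_{R,L_n^0})$, for a fixed $C_1$. As $L^0_{n,i}\leq1/\ep_n$, there are at most $C|\log\ep|^k$ possible values of $L_n^0$ when $\ep_n=\ep$. The covering bounds above show that these $n$ form a small set, which is a contradiction.
\end{proof}

\section{Asymptotic analysis of the flow}\label{asymp}

\subsection{The rate}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{energy} and the monotonicity of the energy, the integral of $V^2$ over the times at which $E$ lies in a given interval is at most the length of that interval. Hence $\int_{\{V\leq\ep\}}V^2\leq\ep\,\mathcal N(\ep)$. For $1\leq p\leq2$ and $j\geq1$ we deduce
\[
\int_{\{2^{-j-1}<V\leq2^{-j}\}}V^p\leq2\cdot2^{-j(p-1)}\mathcal N(2^{-j}),\qquad\int_{\{V>1/2\}}V^p\leq2\Lambda.
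\]
For $p>1$ the sum over $j$ converges by Theorem \ref{sard}. For $p=1$, the times in $[0,t]$ with $V\leq1/(2+t)$ contribute at most $1$, so
\[
\int_0^tV\leq1+2\Lambda+2\sum_{2\leq2^j\leq2+t}\mathcal N(2^{-j}).
\]
Theorem \ref{sard} gives both length bounds.
\end{proof}

We will need the following consequence of \cite[Lemma 3.2]{RThor}. There is $c=c(\gamma)>0$ such that if $\inj_{g(t)}(x)\geq r$ and $\mathcal L:=|\int_t^{t'}\norm{\pt g}_{L^2}|\leq cr^{1/2}$, with no singular time between $t$ and $t'$, then
\begin{equation}\label{horizontal}
|g(t')-g(t)|_{C^j(g(t))}(x)\leq C(j,\gamma)\,r^{-1/2}\mathcal L.
\end{equation}

\begin{proof}[Proof of Theorem \ref{asymptotics}]
Let $A_j=1+\int_0^{2^{j+2}}V$, so that $A_j=2^{o(j)}$ by Theorem \ref{main}. The Hardy--Littlewood maximal function of $V\mathbf 1_{[0,2^{j+2}]}$ exceeds $jA_j2^{-j}$ only on a set of measure at most $C2^j/j$. Let $\mathcal T\cap[2^j,2^{j+1})$ consist of the regular times outside this set. Then $\mathcal T$ has density one. Since $V$ is continuous at regular times, \eqref{hopf} gives the stated estimates with $\varrho=CjA_j2^{-j}$ on $[2^j,2^{j+1})$.

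The proof of \cite[Proposition 3.1]{RT} extracts the required subsequence from any times $t_i\to\infty$ with $V(t_i)\to0$. If $|t_i'-t_i|\leq t_i^{1-\delta}$, then $\int_{t_i}^{t_i'}V\to0$. Hence $\norm{u(t_i')-u(t_i)}_{L^2}\to0$, and the energy bound and \eqref{horizontal} give the last claim.
\end{proof}

\subsection{A proof of Theorem \ref{generic}}

Let $\mathcal S(G)$ be the set of area measures of weakly conformal harmonic maps into $(N,G)$ from closed, possibly disconnected, Riemann surfaces. We show that all limit points of $\alpha(u(t))$ lie in $\mathcal S(G)$, and that generically $\mathcal S(G)$ is totally disconnected. For the first step we must consider arbitrary sequences of times, as Jendrej, Lawrie and Schlag \cite{JLS} do for the harmonic map flow into $S^2$.

\begin{lemma}\label{alltimes}
For any smooth $G$ and any solution with $T=\infty$, every weak limit point of $\alpha(u(t))$ as $t\to\infty$ belongs to $\mathcal S(G)$.
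\end{lemma}

\begin{proof}
Let $\mathfrak m_t$ be the measure on $M$ with density $\int_{t-1}^t(|\pt u|^2+|\pt g|^2)$. Its total mass tends to $0$. Let $t$ be large, and let $B_r=B_r(x)$ be a $g(t)$-ball with $r\leq\min(1,\inj_{g(t)}(x))$ and $E(u(t);B_r)\leq\kappa_0$. We claim that
\begin{equation}\label{parabolic}
r^2\int_{B_{r/4}}|\tau_g(u)(t)|^2\leq C\,\mathfrak m_t(B_r).
\end{equation}

The injectivity radius is at least $cr$ on $B_r$, and $\int_{t-r^2}^t\norm{\pt g}_{L^2}\leq r\,\mathfrak m_t(M)^{1/2}$. By \eqref{horizontal}, the metrics on $B_r\times[t-r^2,t]$ are smoothly close to $g(t)$. Rescale this region parabolically to $B_1\times[-1,0]$. The space-time integral of $|\pt u|^2+|\pt g|^2$ is invariant under the rescaling. Since $\pt g$ is the real part of a holomorphic differential,
\[
y:=\norm{\pt g}_{L^\infty(B_{7/8})}\leq C\norm{\pt g}_{L^2(B_1)}.
\]
Put $z=\norm{\pt u}_{L^2(B_1)}$, so that $\int_{-1}^0(y^2+z^2)\leq C\mathfrak m_t(B_r)$. For a cut-off $\chi$ supported in $B_{7/8}$,
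\[
\Big|\frac d{dt}\int\chi^2|du|^2\Big|\leq C(z^2+\Lambda^{1/2}z+\Lambda y).
\]
Thus the energy on $B_{3/4}$ stays below $2\kappa_0$. By \eqref{small} and Ladyzhenskaya's inequality, $\norm{du}_{L^4(B_{1/2})}^4\leq C(1+z^2)$. As the area form is constant in time, differentiating the equation gives
\[
\na_t\pt u=\Delta\pt u+\tr R^N(\pt u,du)du-\operatorname{div}(\pt g\cdot du).
\]
Test this with $\chi^2\pt u$, where now $\chi$ is supported in $B_{1/2}$ and equals $1$ on $B_{1/4}$. Estimating the curvature term by Ladyzhenskaya's inequality, we find
\[
\frac d{dt}\int\chi^2|\pt u|^2\leq C\norm{du}_{L^4(B_{1/2})}^4\int\chi^2|\pt u|^2+C(z^2+y^2).
\]
Gronwall's lemma, started at a time with $z^2\leq C\mathfrak m_t(B_r)$, proves \eqref{parabolic}.

If $r$ is fixed as $t\to\infty$, we also have
\begin{equation}\label{conformal}
\norm{\Phi(u,g)(t)}_{L^1(B_{r/8})}\to0.
\end{equation}
Indeed, choose $t'\in[t-r^2,t]$ with $V(t')\to0$. By \eqref{small} and \eqref{parabolic}, both $u(t)$ and $u(t')$ are bounded in $H^2(B_{r/8})$. Their difference tends to $0$ in $L^2$, hence in $H^1(B_{r/8})$. Now use \eqref{horizontal}, and \eqref{hopf} at time $t'$.

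Let $t_n\to\infty$ be such that $\alpha(u(t_n))$ converges, and fix a free ultrafilter on $\N$. Let $\varphi:D_1\to(M,g(t_n))$ be a conformal embedding. Apply the Schwarz lemma and Koebe's theorems to a lift of $\varphi$ to the hyperbolic disc. They show that $|d\varphi|$ is comparable to $|d\varphi(0)|$ on $D_{1/2}$, and that $\varphi(D_{1/2})$ is covered by boundedly many balls $B_{r/4}$, with $r=c|d\varphi(0)|\leq1$, for which $B_r$ is an embedded disc in $\varphi(D_1)$. So \eqref{parabolic} implies \eqref{T} with $\mathfrak m_n=C\mathfrak m_{t_n}$, and Lemmas \ref{bubbles} and \ref{neck} apply to $u_n=u(t_n)$. The area of $u_n$ outside $Z_R$ is at most
\[
C\sum_{\om_j>R}\norm{\na u_n}_{L^2(C_j)}\,b_j\leq C\big(e^{-R/2}+\norm{\tau_{h_n}(u_n)}_{L^2(h_n)}\big).
\]
Hence $\alpha(u_n)\rightharpoonup\alpha(u_\infty)$. The harmonic map $u_\infty$ is automatically weakly conformal on the spheres of $\bar Z$. On the other components the hyperbolic metrics converge locally \cite{Wol}, so it is weakly conformal there by \eqref{conformal}.
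\end{proof}

The second step is a weak form of the bumpy metric theorems of White \cite{Wh} and Moore \cite{Mo}. The direct proof below needs no restriction on the dimension, on branch points or on multiple covers.

\begin{lemma}\label{bumpy}
Let $\phi\in C^\infty(N)$. For a residual set of smooth metrics $G$, the set $\{\int\phi\,d\alpha:\alpha\in\mathcal S(G)\}$ has empty interior in $\R$.
\end{lemma}

\begin{proof}
Choose countably many smooth families $(\Sigma,h_\si)$, each parametrised by a closed ball, that together contain every closed, possibly disconnected, Riemann surface. Let $\mathcal A_j(G)$ be the set of values $\int\phi\,d\alpha(v)$, where $v$ is weakly conformal and harmonic on a member of one of the first $j$ families and $\norm v_{C^1}\leq j$. By elliptic regularity, $\{(G,y):y\in\mathcal A_j(G)\}$ is closed. Thus $\{G:[b,c]\subset\mathcal A_j(G)\}$ is closed for all rational $b<c$. It suffices to show that these sets have empty interior. For $G$ outside their union, each $\mathcal A_j(G)$ is then nowhere dense, and Baire's theorem applies to $\bigcup_j\mathcal A_j(G)$.

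Fix $G$ and put $G_a=e^{a\phi}G$, extended to $U$ using $\phi\circ\pi$. By Fubini's theorem it is enough to show that
\[
\{(a,y):\ |a|\leq1,\ y\in\mathcal A_j(G_a)\}
\]
is a null set in $\R^2$. The corresponding triples $(v,\si,a)$ form a compact set, so we may work near one of them. Repeat the construction in Proposition \ref{reduction} with no necks and with $a$ appended to $\nu$. This gives a smooth function $F(x,a)$, where $x$ stands for the other components of $\xi$. Every nearby triple has $f=0$ and is critical in both the map and the domain metric. It therefore gives a point with
\[
\partial_xF=0,\qquad\partial_aF=\int\phi\,d\alpha(v),
\]
where the area is that of $G_a$. We must show that $\Psi=(a,\partial_aF)$ maps $\{\partial_xF=0\}$ to a null set.

Let $K_\xi$ be the kernel of $d(\partial_xF)$ at $\xi$. The identity
\[
0=d(dF)=d(\partial_aF)\wedge da+\sum_id(\partial_{x_i}F)\wedge dx_i
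\]
shows that $d\Psi$ has rank at most $1$ on $K_\xi$. The points of $\{\partial_xF=0\}$ at which $d(\partial_xF)$ has a given rank $l$ lie locally in a submanifold defined by $l$ of the equations. Its tangent space at each of these points is $K_\xi$. They are thus critical points of the restriction of $\Psi$ to the submanifold, and Sard's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $G$ satisfy Lemma \ref{bumpy} for every $\phi$ in a countable dense subset of $C^\infty(N)$. For each such $\phi$, the function $t\mapsto\int\phi\,d\alpha(u(t))$ is bounded and eventually continuous, so its limit points form an interval. By Lemmas \ref{alltimes} and \ref{bumpy}, this interval is a point. Hence $\alpha(u(t))$ converges to some $\alpha(v)\in\mathcal S(G)$. The difference between energy and area is at most $C\norm\Phi_{L^1}$, which tends to $0$ along a sequence of times by \eqref{energy} and \eqref{hopf}. This proves (i).

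For (ii), regard $(u(t),g(t))$ as a path of pairs modulo orientation-preserving diffeomorphisms, with the $L^2$ topology on maps and the smooth topology on metrics. The quotient is Hausdorff, because diffeomorphisms act properly on metrics. Any times $t_n\to\infty$ can be moved by at most $1$ so that $V(t_n)\to0$. By \eqref{energy} and \eqref{horizontal}, this does not affect limits in the quotient. By the proof of \cite[Proposition 3.1]{RT}, a subsequence converges to a branched minimal immersion $\bar u:(M,\bar g)\to N$ with the same action on $\pi_1$ as $u(0)$. Strong convergence off a finite set gives $\alpha(\bar u)\leq\alpha(v)$. Since the path is continuous, it remains to show that there are only finitely many such pairs up to diffeomorphism.

We use the factorisation theorem of \cite{GOR,Gul}. A branched minimal immersion of a closed connected Riemann surface is a holomorphic branched cover of a \emph{prime} one, for which distinct points of the domain give distinct germs of oriented surfaces. A prime map is determined up to biholomorphism by any one of these germs. The image of $\bar u$ lies in that of $v$, so by Baire's theorem $\bar u$ shares a germ with a component of $v$, up to orientation. Hence $\bar u=v_0\circ\varpi$, where $v_0:\Sigma_0\to N$ belongs to a finite list of prime maps and $\varpi$ is holomorphic.

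The map $\varpi$ is injective on $\pi_1$, with image of finite index. Its lift to the corresponding cover of $\Sigma_0$ is a nonconstant holomorphic map between surfaces of the same genus $\gamma\geq2$. By Riemann--Hurwitz it is an isomorphism. So $\varpi$ is unbranched, and $\Sigma_0$ has only finitely many unbranched covers of genus $\gamma$.
\end{proof}

\appendix

\section{Optimality of the rate}\label{example}

We prescribe a spiralling path and build a target in which it solves \eqref{flow} exactly. The idea of making a flow wind towards a circle of critical points comes from \cite{Top,KRT}.

\begin{proof}[Proof of Theorem \ref{sharp}]
We may assume that $\psi$ is nondecreasing. On multiplying it by $\log(et)$, we see that it suffices to prove the bounds up to constant factors. Take $\chi\in C_c^\infty((1,2))$ with $\chi\geq0$ and $\int\chi=1$, and set
\[
\hat\psi(t)=\int\chi(s)\psi(te^s)\,ds\geq\psi(et),\qquad x(t)=\int_1^t\frac{\hat\psi(s)}s\,ds.
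\]
Then $x(t)\to\infty$, $x(t)=t^{o(1)}$, and $x(t)\geq\psi(t)$ for $t\geq e$. Define $w$ by $w(x(t))=\dot x(t)=\hat\psi(t)/t$. Every $(t\pt)^j\hat\psi$ is $O(\psi(e^2t))$, and $\frac d{dx}=\hat\psi^{-1}t\pt$. So $w$ and all its derivatives are $O(t^{-1/2})$, and hence decay faster than any power of $x$.

Let $g^x$, $x\in\R$, be a nonconstant smooth $2\pi$-periodic curve of hyperbolic metrics whose velocity $k^x=\partial_xg^x$ is always the real part of a holomorphic quadratic differential. For example, take the horizontal lift of a short arc in Teichm\"uller space and traverse it with parameter $\sin x$. Differentiating $\tr_{g^x}k^x=0$ gives $\tr_{g^x}\partial_xk^x=|k^x|^2$. For large $x$, define a function and a tensor on $M$ by
\begin{align*}
H_x&=\int_x^\infty w(s)\big(1+s^{-4}+\eta^{-2}|k^s|_{g^s}^2\big)\,ds,\\
A_{x,y}&=\Big(H_x+\Big(y-\frac1x\Big)\frac{w(x)}{x^2}\Big)g^x+\frac{2w(x)}{\eta^2}\,k^x.
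\end{align*}
Multiply $A$ by fixed cut-off functions of $x-x_0$ and of $x^2(y-1/x)$, to obtain a tensor $\tilde A$ that is supported in $\{x\geq x_0,\ |y-1/x|\leq x^{-2}\}$ and equals $A$ near $\{y=1/x,\ x\geq x_0+1\}$. For large $x_0$, the translates of this support by multiples of $2\pi$ in $x$ are disjoint. By the decay of $w$,
\[
G=dx^2+dy^2+G_{x,y},\qquad G_{x,y}=g^x+\sum_{j\in\mathbb Z}\tilde A_{x+2\pi j,y}\qquad(|y|\leq1),
\]
converges smoothly, and for large $x_0$ it is a metric on $(\R/2\pi\mathbb Z)\times(\R/2\mathbb Z)\times M$.

For $t$ with $x(t)\geq x_0+1$, put
\[
u(t)=\big(x(t),\,1/x(t),\,\mathrm{id}_M\big),\qquad g(t)=g^{x(t)}.
\]
The trace-free part of $u^*G$ is $\frac12\Rea\Phi=2\eta^{-2}wk^x$. Thus $\Phi$ is holomorphic and $\frac{\eta^2}4\Rea P_g\Phi=wk^x=\pt g$. Holomorphy of $\Phi$ also means that $\tau_g(u)$ is orthogonal to the image of $du$, so its $M$-component vanishes. The other two components are
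\begin{align*}
-\tfrac12\tr_g\partial_xG_{x,y}&=-\big(\partial_xH_x+wx^{-4}+\eta^{-2}w|k^x|^2\big)=w=\dot x,\\
-\tfrac12\tr_g\partial_yG_{x,y}&=-wx^{-2}=\tfrac d{dt}(1/x).
\end{align*}
So $(u,g)$ solves \eqref{flow}. The maps are injective on $\pi_1$, $|du|$ is bounded, and $g$ stays in a compact family. Finally, $\norm{\tau_g(u)}_{L^2}\geq c\dot x\geq c\psi(t)/t$, and each of $u$ and $g$ has length at least $c\,x(t)-C$ up to time $t$. Translating time so that the solution starts at $0$ changes only the constants.
\end{proof}

\end{document}
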